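\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[parfill]{parskip}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\del}{\partial}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Stein surfaces without genus one Lefschetz fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there are Stein surfaces which admit no Lefschetz fibration of genus zero or one over the disk. We determine exactly when such a fibration, compatible with the contact boundary, exists on the Milnor fiber of an isolated hypersurface singularity, and on the complement of a smooth ample curve of genus at least two.
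\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a compact Stein surface and let $\xi$ be the contact structure on its boundary. Loi and Piergallini \cite{lp} and Akbulut and Ozbagci \cite{ao} proved that $W$ is the total space of a Lefschetz fibration over $D^2$, and the open book on the boundary can be taken to support $\xi$ \cite{pl}. We call the least fiber genus of such a fibration the \emph{Lefschetz genus} of $W$ and denote it by $lg(W)$. It is bounded below by the support genus of $\xi$ \cite{eo}.

Ozbagci \cite{oz} showed that $lg(DT^*\Sigma)=1$ for every closed orientable surface $\Sigma$ of positive genus, so the Lefschetz genus need not grow with the topology of $W$. Upper bounds for knot traces were given by Tanaka \cite{tan}. Genus zero is known to be very restrictive, by the work of Etnyre \cite{et}, Wendl \cite{we}, and Ghiggini, Golla and Plamenevskaya \cite{ggp}. Genus one has proved much harder to obstruct (see \cite{bv}). No contact structure of support genus greater than one is known, and two natural families of candidates, iterated connected sums \cite{os} and Boothby--Wang bundles \cite{bw}, have recently been eliminated. As far as we know, it has likewise been open whether every Stein surface has a Lefschetz fibration of genus one.

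In this article we show that the answer is no. For example, the Milnor fiber of $x^4+y^4+z^4$ has no Lefschetz fibration of genus at most one, \emph{even as a smooth $4$-manifold} (Theorem~\ref{thm: smooth}). Moreover, we settle the question completely for two basic families of Stein surfaces.

The first family consists of the complements of smooth ample curves $C\subset X$ of genus at least two. We prove that $lg(X\setminus \nu C)\le 1$ if and only if $X$ is an $S^2$-bundle and $C$ is a section (Corollary~\ref{cor: ample}). In the exceptional case the fibration is obtained from Ozbagci's. It follows that Wendl's theorem on the fillings of planar open books has no analogue in genus one, even if the open book is allowed to depend on the filling (Corollary~\ref{cor: wendl}).

The second family consists of the Milnor fibers $W_f$ of isolated singularities $f:(\C^3,0)\to(\C,0)$. Let $\gamma(f)$ be the genus of the Milnor fiber of a generic plane section of $f$. A generic linear projection shows that $lg(W_f)\le\gamma(f)$, and we prove in Theorem~\ref{thm: milnor} that
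\[
lg(W_f)\ \left\{\begin{array}{ll} =\gamma(f) & \mbox{if $\gamma(f)\le 2$,}\\ \ge 2 & \mbox{if $\gamma(f)>2$.}\end{array}\right.
\]
Thus $W_f$ has a genus one Lefschetz fibration only when the linear projection already provides one of genus at most one. For smoothings of Gorenstein singularities of any embedding dimension, we show that $lg\le 1$ forces the singularity to be rational or elliptic (Theorem~\ref{thm: pa}).

The method is as follows. A genus one Lefschetz fibration embeds in a blown-up elliptic surface, by the capping construction of \cite{ao2} and \cite{el}, much as a planar one embeds in a rational surface in \cite{et}. We cut a filling of a singularity link out of this elliptic surface and glue in the resolution. Taubes' canonical curve in the new manifold then forces the exceptional set to lie in something that is numerically an elliptic fiber. For two borderline singularities we also use the Seiberg--Witten invariant to compare this fiber with the original one. The idea of gluing different fillings to one cap and applying Taubes' theorem appears in work of Stipsicz \cite{st}. The positivity of adjoint classes, and its role in symplectic sums, was studied by Li and Zhang \cite{lz} and by Usher \cite{u}. Our method gives no lower bound greater than two.

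\section{Genus one Lefschetz fibrations and elliptic surfaces}\label{sec: cap}

\subsection{Conventions}
A \emph{Lefschetz fibration} on a compact oriented $4$-manifold $W$ is one over $D^2$ whose regular fiber is connected with nonempty boundary, and whose critical points are modeled on $z_1^2+z_2^2$ in charts compatible with the orientations. We say so explicitly when closed fibers are meant. The vanishing cycles are arbitrary. If they are all homologically nontrivial in the fiber, then $W$ has a Stein structure whose contact boundary is supported by the induced open book \cite{ao,lp,pl}.

We define $lg(W)\in\{0,1,\dots,\infty\}$ as in the Introduction for any strong symplectic filling $W$ of a connected contact manifold $(Y,\xi)$. It depends only on the oriented smooth manifold $W$ and the isotopy class of $\xi$. In particular, our lower bounds also apply to exact symplectic Lefschetz fibrations.

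We put $v=2\chi+3\sigma$. This is additive under gluing along closed $3$-manifolds, and it equals $K^2$ for a closed symplectic $4$-manifold with canonical class $K$. If $W$ fills $(Y,\xi)$ and $c_1(\xi)$ is torsion, then $\theta(\xi)=c_1^2(W)-v(W)$ depends only on $\xi$ \cite{go}. We identify Poincar\'e dual classes and write
\[ p_a(D)=1+\tfrac12(D^2+K\cdot D). \]
An \emph{exceptional sphere} is an embedded symplectic sphere of square $-1$. For a compatible almost complex structure $J$, a \emph{$J$-cycle} is a finite, possibly empty, sum of closed irreducible $J$-holomorphic curves with positive integer coefficients. Two distinct irreducible curves are disjoint or have positive intersection number. An irreducible curve $B$ has $p_a(B)\ge0$, with equality only if it is an embedded sphere \cite{ms}.

\begin{theorem}[Taubes \cite{t1}, see also \cite{li,ms}]\label{thm: taubes}
Let $Z$ be a closed symplectic $4$-manifold with $b_2^+>1$, and let $J$ be any compatible almost complex structure. Then $K$ is represented by a $J$-cycle. A smoothly embedded sphere $e$ with $e^2=K\cdot e=-1$ is homologous to an exceptional sphere, and hence to a connected $J$-cycle.
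\end{theorem}

\subsection{Capping off}
We write $E(N)$ for the elliptic surface with a section and Euler characteristic $12N$. The following is the construction of \cite{ao2,el}, with some of its features recorded for later use.

\begin{proposition}\label{prop: cap}
Let $W$ be a strong filling with $lg(W)\le1$. After rescaling, $W$ embeds in a closed symplectic manifold $(M,\omega)$ with the following properties.

{\rm(1)} $M$ is diffeomorphic to $E(N)\#k\CPb$ for some $N\ge3$ and $k\geq 0$, and $b_2^+(M\setminus W)\ge2$.

{\rm(2)} $W$ lies in the interior of a compact domain $\Omega$ whose boundary is fibered by symplectic tori in the fiber class $F$ of $E(N)$.

{\rm(3)} There are $2$-cycles $S_1,\dots,S_b$ in $M\setminus W$ which meet $\Omega$ in disjoint symplectic disks. Each disk meets each torus fiber of $\del\Omega$ once, positively and $\omega$-orthogonally.

{\rm(4)} If $W$ is a Liouville domain, its Liouville form extends to a primitive of $\omega$ on $\Omega\setminus\bigcup S_j$.
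\end{proposition}

\begin{proof}
After stabilizing, we may assume that the fiber $P$ has genus one. Let $\phi$ be the monodromy and let $A\in SL_2(\Z)$ be the mapping class it induces on the closed torus. Attaching Weinstein handles along nonseparating curves in the pages, we may also assume that $\det(A-I)\ne0$.

On the mapping torus $P_\phi\to S^1_\vartheta$, choose a $1$-form $\beta$ which is a Liouville form on each fiber and equals $e^t d\psi$ on a collar $(-\ep,0]_t\times\del P$. Let $\rho$ be the squared radius on $D^2$. For large $\Lambda$, the form $\beta+\Lambda\rho\,d\vartheta$ is a Liouville form on
\[ \big((1-\ep,1]_\rho\times P_\phi\big)\cup\big((-\ep,0]\times\del P\times D^2\big), \]
and its Liouville field points out of both faces (cf. \cite{lvw1}). The contact structure on the rounded boundary is supported by $(P,\phi)$. So we can attach this collar to a small multiple of $W$, inserting a piece of the symplectization in between. Next we cap off each component of $\del P\times D^2$ by $D^2\times D^2$ with a product symplectic form, and call the result $\Omega$. The disks $\{0\}\times D^2$ are symplectic and the Liouville form extends to their complement. Smoothly, $\Omega$ is the Lefschetz fibration with closed fibers obtained by capping off $P$.

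Let $Q\to D^2$ be a Lefschetz fibration with torus fibers, given by a positive factorization of $A^{-1}$ followed by the $24$ twists defining $E(2)$. Then $Q$ is simply connected, $b_2^+(Q)\ge2$, and $Q$ has a symplectic form with symplectic fibers \cite[Chapter 10]{gs}. Scale this form so that the fibers of $Q$ and $\del\Omega$ have equal area, and let $\omega_0$ and $\omega_1$ be the restrictions to $\del\Omega=-\del Q$ of the forms on $\Omega$ and $Q$. Since $\det(A-I)\neq0$, the fiber generates $H_2(\del\Omega;\R)$, and therefore $\omega_1-\omega_0=d\eta$ for some $\eta$. For large $\Lambda'$, the form $\omega_0+d(t\eta)+\Lambda'dt\wedge d\vartheta$ is symplectic on $[0,1]_t\times\del\Omega$. We use this collar to join $\Omega$ to $Q$, obtaining $M$.

By the Kas--Moishezon classification of genus one Lefschetz fibrations over $S^2$ \cite[Chapter 8]{gs}, we have $M\cong E(N)\#k\CPb$, where $12N>24$ is the number of vanishing cycles which are essential in the torus. Finally, the boundary of each disk $\{0\}\times D^2$ bounds in $M\setminus\operatorname{int}\Omega$, which gives the cycles $S_j$.
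\end{proof}

We regard the Seiberg--Witten invariant as an element of the group ring of the second homology, where a class $a$ corresponds to the monomial $t_a$.

\begin{lemma}\label{lem: sw}
If $M=M'\#m\CPb$, then $m\le k$. If $m=k$, then $F\in H_2(M')$ and $SW_{M'}=\pm(t_F-t_F^{-1})^{N-2}$.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_k$ and $a_1,\dots,a_m$ be the generators of the $\CPb$ summands in the two decompositions. The invariant of $E(N)$ and the blow-up formula \cite{gs} give
\[ SW_{M'}\prod_{i=1}^m(t_{a_i}+t_{a_i}^{-1})=\pm(t_F-t_F^{-1})^{N-2}\prod_{j=1}^k(t_{e_j}+t_{e_j}^{-1}) \]
in the unique factorization domain $\Z[H_2(M)]$. The classes $a_i$ are primitive and independent, so the factors $t_{a_i}+t_{a_i}^{-1}$ are pairwise non-associate irreducibles. None of them divides $t_F\pm1$. Hence each is one of the factors $t_{e_j}+t_{e_j}^{-1}$, and both claims follow.
\end{proof}

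\subsection{Replacing a filling by a resolution}\label{subsec: replace}
Consider a normal surface singularity, embedded in some $\C^l$. Let $R$ be the preimage of a small ball under its minimal resolution, and let $E=\bigcup E_i$ be the exceptional set. Then $R\setminus E$ is a collar of the link $\del R$. Choose small numbers $\kappa_i>0$ such that $-\sum \kappa_iE_i$ is positive on every $E_j$. Then $R$ has a K\"ahler form
\begin{equation}\label{eq: kahler}
d\lambda_0+\tau,
\end{equation}
where $\lambda_0$ is pulled back from the standard Liouville form on $\C^l$, and $\tau$ is a closed form with compact support in the interior of $R$ which is dual to $-\sum \kappa_iE_i$. In this way $R$ is a strong filling of the link with its canonical contact structure.

Let $V$ be any strong filling of this link, and \emph{suppose that $V$ is symplectically embedded in a strong filling $W$ with $lg(W)\le1$}. We allow $V=W$. Take $M$ as in Proposition~\ref{prop: cap}, remove $V$, and glue in a small multiple of $R$ together with a piece of the symplectization. We obtain a closed symplectic manifold $\widehat Z$ with $b_2^+>1$. Now blow down exceptional spheres in the complement of $E$ until none is left. Let $Z$ be the result and let $m$ be the number of blow-downs.

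Since $\widehat Z\setminus E$ is diffeomorphic to $M\setminus V$, we have $M=M'\#m\CPb$, where $M'$ is obtained from $Z$ by replacing a small neighborhood of $E$ with $V$. As $v(M)=-k$, Lemma~\ref{lem: sw} yields
\begin{equation}\label{eq: main}
K_Z^2=v(R)-v(V)+m-k,\qquad m\le k .
\end{equation}
Fix a compatible $J$ on $Z$ which is the complex structure near $E$ and is generic elsewhere.

\begin{lemma}\label{lem: neg}
An irreducible $J$-holomorphic curve $B\not\subset E$ with $K_Z\cdot B<0$ is an exceptional sphere which meets $E$.
\end{lemma}

\begin{proof}
The curve $B$ has negative intersection with a $J$-cycle representing $K_Z$, so $B^2<0$. Then $p_a(B)\ge0$ forces $B^2=K_Z\cdot B=-1$ and $p_a(B)=0$. Thus $B$ is an exceptional sphere, and it meets $E$ by the definition of $Z$.
\end{proof}

\section{The Lefschetz genus of the complement of an ample curve}

Throughout this section $h\ge2$ and $n\ge1$. Let $R_{h,n}$ be the disk bundle of Euler number $-n$ over a closed orientable surface $\Sigma$ of genus $h$. It is the minimal resolution of a cone singularity, whose link $Y_{h,n}$ carries the Boothby--Wang contact structure $\xi_{BW}$.

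\subsection{Fillings of Boothby--Wang bundles}
Let $V$ be an exact filling of $(Y_{h,n},\xi_{BW})$. Capping it off with the disk bundle of Euler number $n$, we get a closed symplectic manifold $X$ containing a symplectic surface $C$ of genus $h$ and square $n$. The symplectic class is a positive multiple of $C$, because the form is exact on $X\setminus C$. In particular, $C\cdot e>0$ for every exceptional sphere $e$. We need the following result, which for ample curves on projective surfaces is part of classical adjunction theory.

\begin{theorem}[Li and Zhang {\cite[Section 3]{lz}}]\label{thm: lz}
Let $C$ be a connected symplectic surface of positive genus in a closed symplectic $4$-manifold $X$, such that $C\cdot e>0$ for every exceptional sphere $e$. If $(K_X+C)^2<0$, then $X$ is an $S^2$-bundle and $C$ is a section.
\end{theorem}

\begin{proposition}\label{prop: bw}
If $V$ embeds symplectically in a strong filling $W$ with $lg(W)\le1$, then $X$ is an $S^2$-bundle and $C$ is a section. In particular, $V$ is diffeomorphic to $R_{h,n}$.
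\end{proposition}

\begin{proof}
We apply Section~\ref{subsec: replace} with $R=R_{h,n}$, so that $E$ is a smooth curve of genus $h$ and square $-n$. We have $(K_Z+E)\cdot E=2h-2>0$, and by Lemma~\ref{lem: neg} the class $K_Z+E$ is nonnegative on every other irreducible curve. Hence $(K_Z+E)\cdot K_Z\ge0$ by Theorem~\ref{thm: taubes}, and
\[ (K_Z+E)^2\ge 2h-2>0. \]
On the other hand, $v(R)=1-4h$ and $K_X^2=v(V)+7-4h$, so \eqref{eq: main} gives $K_X^2+K_Z^2\le 8-8h$. By the adjunction formula,
\[ (K_X+C)^2+(K_Z+E)^2=(K_X^2+4h-4-n)+(K_Z^2+4h-4+n)\le0 . \]
Therefore $(K_X+C)^2<0$, and Theorem~\ref{thm: lz} applies.
\end{proof}

\subsection{The case of the disk bundle}
Put $r=2h-2+n$. We first show that $\xi_{BW}$ is recognized by its $\theta$-invariant.

\begin{lemma}\label{lem: recognize}
A strongly fillable contact structure $\xi$ on $Y_{h,n}$ with $c_1(\xi)$ torsion and $\theta(\xi)=\theta(\xi_{BW})$ is contactomorphic to $\xi_{BW}$.
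\end{lemma}

\begin{proof}
The Euler number of $Y_{h,n}$ is negative. By the classification of Giroux \cite{gi} and Honda \cite{ho}, a tight contact structure on it is therefore of one of two kinds. Either it is isotopic to an $S^1$-invariant structure tangent to the fibers over a nonempty multicurve, or it belongs to one of $r+1$ isotopy classes in which the maximal twisting of the fiber is negative. Lisi, Van Horn-Morris and Wendl \cite{lvw2} showed that a structure of the first kind, over an orientable base, can be strongly fillable only if the Euler number is nonnegative. (Its minimal fillings are annulus fibrations, and the Euler number counts their singular fibers.)

The bundle $R_{h,n}$ has Stein structures with $\langle c_1,\Sigma\rangle=c$ for each $c=-r,-r+2,\dots,r$ \cite{go}, and we take the one with $c=-r$ to be conjugate to the one with $c=r$. Their contact boundaries are pairwise non-isotopic \cite{lm1}. They have negative maximal twisting by the slice-Bennequin inequality \cite{lm2}, since the fiber bounds a disk. Hence they are all the strongly fillable structures on $Y_{h,n}$. They satisfy $\theta=-c^2/n-v(R_{h,n})$, while the resolution gives $\theta(\xi_{BW})=-r^2/n-v(R_{h,n})$. So $\xi$ is isotopic to $\xi_{BW}$ or to its conjugate. These two are interchanged, up to isotopy, by a bundle map reversing the orientations of the base and the fiber.
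\end{proof}

\begin{proposition}\label{prop: disk}
The disk bundle $R_{h,n}$ has a genus one Lefschetz fibration whose boundary open book supports $\xi_{BW}$.
\end{proposition}

\begin{proof}
We start with Ozbagci's genus one Lefschetz fibration on $DT^*\Sigma$, in its description as a complexified Morse function \cite[Section 4]{oz}. Its last vanishing cycle $c$ is nonseparating and belongs to a maximum of the Morse function. Near this point the fibration is $\mathrm{const}-z_1^2-z_2^2$, with $\Sigma$ as the real locus. The cocore of the corresponding $2$-handle is the thimble over the outward real ray, which is the cotangent disk at the maximum. Consequently, lowering the framing of this handle by $r$ produces the disk bundle of Euler number $2h-2-r=-n$.

We realize $c$ as a Legendrian knot on a page and stabilize it $r$ times with the same sign. Each stabilization is realized on the page by plumbing a boundary-parallel positive Hopf band and sliding $c$ over it \cite[Section 3]{et}. This does not change the genus, so we obtain a genus one Lefschetz fibration on $R_{h,n}$. The Stein structure of the original fibration has $\langle c_1,\Sigma\rangle=0$, by the adjunction inequality \cite{lm2}. Since $\Sigma$ runs once over the handle, the new one has $\langle c_1,\Sigma\rangle=\pm r$. By Lemma~\ref{lem: recognize}, its boundary is contactomorphic to $\xi_{BW}$.

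Finally, every orientation-preserving diffeomorphism of $Y_{h,n}$ is isotopic to a bundle map, by Waldhausen's theorem, and so extends over $R_{h,n}$. We transport the fibration by such an extension.
\end{proof}

Together, the two propositions and the last paragraph prove the following.

\begin{theorem}\label{thm: bw}
For $h\ge2$, an exact filling $V$ of $(Y_{h,n},\xi_{BW})$ has $lg(V)\le1$ if and only if it is diffeomorphic to $R_{h,n}$. Otherwise, every strong filling in which $V$ embeds symplectically has Lefschetz genus at least two.
\end{theorem}

\begin{corollary}\label{cor: ample}
Let $C$ be a connected symplectic surface of genus at least two in a closed symplectic $4$-manifold $X$, dual to a positive multiple of the symplectic class. Then $lg(X\setminus\nu C)\le1$ if and only if $X$ is an $S^2$-bundle and $C$ is a section.
\end{corollary}

For instance, $lg\ge2$ for the complement of a smooth plane curve of degree at least four, and for the complement of a Donaldson divisor of large degree in any integral symplectic $4$-manifold.

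\subsection{A smooth obstruction}
Let $W$ be the Milnor fiber of $x^d+y^d+z^d$ with $d\ge4$, or of $x^2+y^6+z^6$. It is a simply connected Stein filling of $(Y_{h,n},\xi_{BW})$ with $c_1=0$, where $(h,n)$ is $(\binom{d-1}{2},d)$ or $(2,2)$, respectively. Its second homology is generated by embedded spheres of square $-2$.

\begin{theorem}\label{thm: smooth}
The smooth manifold $W$, with either orientation, has no Lefschetz fibration of genus zero or one.
\end{theorem}

\begin{proof}
Suppose it has one. A null-homologous vanishing cycle would give a class of square $-1$, but the intersection form of $W$ is even. So the fibration determines a Stein structure $J'$, with some contact boundary $\xi'$. A homologically essential sphere $a$ in a Stein surface satisfies $a^2+|\langle c_1,a\rangle|\le-2$ \cite{lm2}. Hence the orientation is the complex one and $c_1(J')=0$. It follows that $\theta(\xi')=-v(W)=\theta(\xi_{BW})$, so $\xi'$ is contactomorphic to $\xi_{BW}$ by Lemma~\ref{lem: recognize}. Theorem~\ref{thm: bw} now says that $W$ is diffeomorphic to $R_{h,n}$, which is not simply connected.
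\end{proof}

Wendl \cite{we} proved that a planar open book extends, as a Lefschetz fibration, over every strong filling. Proposition~\ref{prop: disk} and Theorem~\ref{thm: smooth} give the following contrast.

\begin{corollary}\label{cor: wendl}
There are infinitely many contact $3$-manifolds which are supported by a genus one open book whose monodromy is a product of positive Dehn twists, but have a Stein filling that carries no genus one Lefschetz fibration at all.
\end{corollary}

\section{The Lefschetz genus of a Milnor fiber}

\subsection{The arithmetic genus}
The \emph{arithmetic genus} of a normal surface singularity is the maximum of $p_a(D)$ over the nonzero effective divisors $D$ supported on $E$. It is zero for rational singularities, and the singularity is called \emph{elliptic} when it is one \cite{wa}.

We return to the setting of Section~\ref{subsec: replace}, and assume in addition that $c_1(V)=0$. Then the contact structure on the link has $c_1=0$, so there is an integral divisor $\Delta$ supported on $E$ with $\Delta\cdot E_i=-K\cdot E_i$ for all $i$. If $\Delta=0$, the arithmetic genus is zero. Assume that $\Delta\ne0$. Since the resolution is minimal, we have $\Delta\cdot E_i\le0$ for all $i$. As $E$ is connected and negative definite, every $E_i$ then occurs in $\Delta$ with coefficient at least one. Put $L=K_Z+\Delta$.

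\begin{proposition}\label{prop: fiber}
We have $m=k$. Moreover, there is a connected $J$-cycle $G=\sum n_iG_i$ in $Z$, whose support contains $E$, such that
\[ G\cdot G_i=L\cdot G_i=0\ \mbox{ for all $i$},\qquad K_Z\cdot G=0 . \]
\end{proposition}

\begin{proof}
Computing $\theta$ from the two fillings $V$ and $R$ gives $v(R)-v(V)=\Delta^2$. Thus, by \eqref{eq: main},
\[ L^2=K_Z^2-\Delta^2=m-k\le0 . \]
The class $L$ vanishes on each $E_i$, and by Lemma~\ref{lem: neg} it is nonnegative on every other irreducible curve. It is represented by the sum of $\Delta$ and a $J$-cycle in the class $K_Z$. Therefore $L^2=0$, and $L$ vanishes on every irreducible component of this sum. Let $G$ be the connected component of the sum which contains $E$. Then $G\cdot G_i=L\cdot G_i=0$ for each of its irreducible components, and $K_Z\cdot G=L\cdot G-\Delta\cdot G=0$.
\end{proof}

For real numbers $x_i$, the relations $G\cdot G_i=0$ give Zariski's identity
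\begin{equation}\label{eq: zariski}
\Big(\sum x_in_iG_i\Big)^2=-\sum_{i<j}(x_i-x_j)^2n_in_j\,G_i\cdot G_j .
\end{equation}
So a combination of the $G_i$ has negative square, unless it is a multiple of $G$. The next lemma is the standard numerical argument for degenerate fibers (cf. \cite{aw}).

\begin{lemma}\label{lem: numerical}
Every integral combination $D$ of the $G_i$ has $p_a(D)\le1$.
\end{lemma}

\begin{proof}
We use only that the classes $G_i$ have nonnegative mutual intersections and form a connected graph, that $p_a(G_i)\ge0$, and that $G\cdot G_i=K_Z\cdot G=0$. We argue by induction on the number of classes. If $K_Z\cdot G_i=0$ for all $i$, then $p_a(D)=1+D^2/2\le1$ by \eqref{eq: zariski}.

Otherwise there are at least two classes, and one of them, say $e$, has $K_Z\cdot e<0$. Since $e^2<0$ and $p_a(e)\ge0$, we get $e^2=K_Z\cdot e=-1$. For any class $D$, put $t=D\cdot e$ and $D'=D+te$. Then
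\[ p_a(D')=p_a(D)+\tfrac12t(t-1)\ge p_a(D). \]
We also have $e'=0$, $G'=G$, and $G_i'\cdot G_j'=G_i\cdot G_j+(G_i\cdot e)(G_j\cdot e)$. So the classes $G_i'$ with $G_i\ne e$ satisfy the same hypotheses, and $p_a(D)\le p_a(D')\le1$ by induction.
\end{proof}

Since the support of $G$ contains $E$, we have proved the following.

\begin{theorem}\label{thm: pa}
Let $V$ be a strong filling with $c_1(V)=0$ of the link of a normal surface singularity of arithmetic genus at least two. Then $lg(V)\ge2$, and the same holds for every strong filling in which $V$ embeds symplectically.
\end{theorem}

The hypothesis $c_1(V)=0$ holds for the Milnor fiber of any smoothing of a Gorenstein singularity, and in particular of a complete intersection.

\subsection{The case of two elliptic singularities}\label{subsec: two}
Theorem~\ref{thm: pa} leaves out the elliptic singularities. The two that matter for hypersurfaces are
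\[ \mathrm{(I)}\quad x^2=q_5(y,z),\qquad\qquad \mathrm{(II)}\quad x^2y=q_4(y,z), \]
where $q_5$ and $yq_4$ are products of five pairwise independent linear forms. They are weighted homogeneous, with weights $(5,2,2)$ and $(3,2,2)$.

In both cases the minimal resolution consists of a sphere $E_0$ of square $-3$ and five disjoint spheres $E_1,\dots,E_5$, each meeting $E_0$ once. The numbers $b_i=-E_i^2$ are $(2,2,2,2,2)$ in case (I) and $(2,2,2,2,3)$ in case (II). Each of the five linear forms corresponds to an exceptional orbit of the $\C^*$-action. The closure of this orbit is a line, whose proper transform meets the corresponding $E_i$ transversely. In case (II), the sphere $E_5$ corresponds to the form $y$ and to the $x$-axis. In both cases $\Delta=2E_0+E_1+\dots+E_5$.

\begin{proposition}\label{prop: two}
Let $W$ be a Liouville domain with connected boundary, having a Liouville subdomain $V$ which is deformation equivalent to the Milnor fiber of {\rm(I)} or {\rm(II)}. Then $lg(W)\ge2$.
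\end{proposition}

\begin{proof}
Suppose that $lg(W)\le1$, and take $G$ as in Proposition~\ref{prop: fiber}.

\emph{Step 1: the shape of $G$.} Let $B\not\subset E$ be an irreducible component of $G$. Then $B^2<0$ and $K_Z\cdot B=-\Delta\cdot B$. If $B$ were disjoint from $E$, it would be a sphere with $K_Z\cdot B=0$, and there is no such curve for generic $J$. By Lemma~\ref{lem: neg}, $B$ is therefore an exceptional sphere with $\Delta\cdot B=1$. It meets $E$ transversely in a single point, which lies on one of $E_1,\dots,E_5$. Two such spheres are disjoint, since their sum has negative square by \eqref{eq: zariski}.

If $m_i$ of these spheres meet $E_i$, the equations $G\cdot G_i=0$ imply that $m_i<b_i$ and $\sum_{i=1}^5(b_i-m_i)^{-1}=3$. So the numbers $b_i-m_i$ are $1,2,2,2,2$ in some order. After renumbering, $G$ is a multiple of one of the following cycles $G_*$, where $e$ and $e'$ denote the exceptional spheres:
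\[
\begin{array}{llll}
\mbox{(i)} & \mbox{case (I),} & \mbox{$e$ meets $E_1$,} & G_*=\Delta+E_1+2e;\\
\mbox{(ii)} & \mbox{case (II),} & \mbox{$e$ meets $E_1$, $e'$ meets $E_5$,} & G_*=\Delta+E_1+2e+e';\\
\mbox{(iii)} & \mbox{case (II),} & \mbox{$e$ and $e'$ meet $E_5$,} & G_*=\Delta+E_5+2e+2e'.
\end{array}
\]

\emph{Step 2: $G_*\cdot S_j\ge2$ for some $j$.} We work in $\widehat Z$, where $e$ and $e'$ lift to smoothly embedded spheres. Let $\widehat\Omega\subset\widehat Z$ be the domain corresponding to $\Omega$. Choose a compatible almost complex structure on $\widehat Z$ for which the fibers of $\del\widehat\Omega$ and the disks $S_j\cap\widehat\Omega$ are holomorphic. By Theorem~\ref{thm: taubes}, $e$ is homologous to a connected holomorphic cycle $B$.

Both $K_{\widehat Z}$ and $K_{\widehat Z}-2e$ are Seiberg--Witten basic classes, and $F$ is an essential torus of square zero. The adjunction inequality gives $e\cdot F=0$. Hence each irreducible component of $B$ is either a fiber of $\del\widehat\Omega$ or disjoint from $\del\widehat\Omega$. As $B$ is connected and meets $E$, it lies in the interior of $\widehat\Omega$. Thus $e\cdot S_j\ge0$ for all $j$, and likewise $e'\cdot S_j\ge0$.

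Suppose that $e\cdot S_j=0$ for all $j$. Then $B$ lies in $\widehat\Omega\setminus\bigcup S_j$. Since $V$ is a Liouville subdomain, Proposition~\ref{prop: cap}(4) and \eqref{eq: kahler} show that the symplectic form on this set is the sum of an exact form and a positive multiple of $\tau$. The area of $B$ is then a positive multiple of $-\sum \kappa_i\,e\cdot E_i<0$, which is impossible. So $e\cdot S_j\ge1$ for some $j$.

Let $S$ be the image of this $S_j$ in $Z$. It is a cycle disjoint from $E$, so we may also regard it as a cycle in $M'\setminus V$. Since $e$ has coefficient two in $G_*$,
\[ d:=G_*\cdot S\ge2 . \]

\emph{Step 3: a genus one fibration inside $M'$.} Let $s$ be the linear form corresponding to $E_1$ in (i) and (ii), and let $s=y$ in (iii). For a suitable second linear coordinate $u$ on the $(y,z)$-plane, the singularity is the member $\delta=\ep=0$ of the family
\[
\begin{array}{ll}
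\mbox{(i)} & x^2=s\,p_4(u,s-\delta)+\ep,\\
\mbox{(ii)} & x^2u=s\,p_3(u,s-\delta)+\ep,\\
\mbox{(iii)} & s\,x^2=p_4(u,s-\delta)+\ep .
\end{array}
\]
Here $p_3$ and $p_4$ are binary forms of the indicated degrees, without repeated factors and nonzero at $(1,0)$, and also $p_3(0,1)\neq0$.

We restrict to $|s|\le1$ and compactify the level curves of $s$. In (i) we take the closure with $(x,u)$ in the weighted projective plane $\PP(2,1,1)$. In (ii) we take it with $(x,u)$ in $\PP^2$. In (iii) we take it with $(sx,u)$ in $\PP(2,1,1)$ and $x$ in $\PP^1$. Call the result $\X_{\delta,\ep}$. It is smooth at the added points, for all $\delta$ and $\ep$. Indeed, in the charts at infinity the equation can be solved for $s$, except along the section $[x:u]=[1:0]$ in (ii), where it can be solved for $u$. The map $s$ is proper on $\X_{\delta,\ep}$, and its generic fiber has genus one.

On the resolution of $\X_{0,0}$, the only singular fiber is $s=0$. It consists of $E$ and of the curves below, whose squares are determined by the fact that they are orthogonal to the fiber.

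In (i) there is the line $x=s=0$, with multiplicity two. In (ii) there are the lines $x=s=0$ and $u=s=0$, with multiplicities two and one. These have square $-1$, and the fiber is a copy of $G_*$. In (iii) there are the line $\ell=\{u=s=0\}$ and the sphere $\ell'=\{x=\infty,\ s=0\}$, with multiplicities four and two. They form a chain attached to $E_5$, with $\ell^2=-1$ and $\ell'^2=-2$. A handle slide replaces this chain by two disjoint spheres $\ell$ and $\ell+\ell'$ of square $-1$, each meeting $E_5$ once.

So in each case the resolution of $\X_{0,0}$ is diffeomorphic to a regular neighborhood of $G$ in $Z$. We can choose the diffeomorphism to be the identity near $E$, and it takes the fiber class to $G_*$. Replacing a neighborhood of $E$ by the Milnor fiber on both sides, we obtain an embedding
\[ \X_{\delta,\ep}\subset M'\qquad(0<|\ep|\ll|\delta|\ll1), \]
under which $V$ is the part of $\X_{\delta,\ep}$ in the Milnor ball. A regular fiber $T$ can be moved out of $V$, and hence $T\cdot S=d$.

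\emph{Step 4: the Seiberg--Witten invariant.} The surface $\X_{\delta,0}$ has a simple elliptic singularity at $x=u=0$, $s=\delta$. Its degree $n$ is two in (i) and (iii), and three in (ii). Its Milnor number is $11-n$, and its Milnor fiber $V_0$ lies in $V$. On its resolution, the fiber $s=\delta$ consists of an elliptic curve of square $-n$ and $n$ disjoint spheres of square $-1$.

Let $M_0$ be obtained from $M'$ by replacing $V_0$ with the resolution and blowing down these $n$ spheres. Then $b_2^+(M_0)>1$. Since $S$ misses $V_0$, it determines a cycle in $M_0$, which we also call $S$. The manifolds $M'$ and $M_0$, together with the cycles $S$, agree outside the preimage of a small disk around $s=\delta$. In $M_0$ this preimage is $T\times D^2$. In $M'$ it is the union of $V_0$ and $n$ two-handles, which is a simply connected elliptic fibration with a section, trivial monodromy and Euler characteristic $12$. Hence it is $E(1)\setminus\nu T$.

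We now use Taubes' product formula \cite{t2}. If a closed $4$-manifold is split by a $3$-torus on which some real second cohomology class of the manifold is nonzero, then its Seiberg--Witten invariant is the product of the images of the relative invariants of the two sides. The relative invariant of $T\times D^2$ is $\pm(t_T-t_T^{-1})^{-1}$, and that of $E(1)\setminus\nu T$ is $\pm1$. We apply this to $M'$ and to $M_0$, with the class dual to $S$, and substitute $t_a\mapsto\zeta^{\,a\cdot S}$. The result is that the image of $SW_{M'}$ is $\pm(\zeta^d-\zeta^{-d})$ times the image of $SW_{M_0}$, and the latter is a Laurent polynomial in $\zeta$.

On the other hand, $m=k$ and $F\cdot S=1$. By Lemma~\ref{lem: sw}, the image of $SW_{M'}$ is $\pm(\zeta-\zeta^{-1})^{N-2}$. This does not vanish at $\zeta=e^{\pi i/d}$, because $d\ge2$. We have reached a contradiction.
\end{proof}

\subsection{General case}
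Let $f:(\C^3,0)\to(\C,0)$ have an isolated critical point. A generic linear function, perturbed if necessary, is a Lefschetz fibration on $W_f$ whose fiber is the Milnor fiber of a generic plane section. Its boundary open book supports the canonical contact structure \cite{cnp}. Hence $lg(W_f)\le\gamma(f)$.

\begin{theorem}\label{thm: milnor}
The following are equivalent.

{\rm(1)} $lg(W_f)\le1$.

{\rm(2)} $\gamma(f)\le1$.

{\rm(3)} Either $f$ is equivalent to $x^2+g(y,z)$ with $g$ of multiplicity at most four, or $f$ has multiplicity three and its cubic part has no repeated factor.

Moreover, $lg(W_f)=\gamma(f)$ whenever $\gamma(f)\le2$.
\end{theorem}

\begin{proof}
If (3) holds, a generic plane section has type $A_1$, $A_2$, $A_3$ or $D_4$. This gives (2), and (2) implies (1).

Suppose that (3) fails. If $f$ has multiplicity two, the splitting lemma lets us write $f=x^2+g(y,z)$, where $g$ has multiplicity at least five. Adding a small generic quintic form in $y,z$, we obtain a semi-quasihomogeneous germ $f'$ with principal part of type (I). If $f$ has multiplicity at least three, its cubic part can be written as $x^2\ell$, where $\ell$ is a linear form which may be zero. After a small perturbation of $\ell$ and a linear change of coordinates, it becomes $x^2y$. Adding a small generic quartic form in $y,z$, we obtain a semi-quasihomogeneous germ $f'$ with principal part of type (II). Indeed, for the weights $(3,2,2)$, all the remaining monomials have weight greater than eight.

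Let $B$ be a Milnor ball for $f$, and let $B'\subset B$ be a concentric Milnor ball for $f'$. For small $\ep\neq0$, the Liouville domain $W=\{f'=\ep\}\cap B$ is deformation equivalent to $W_f$. Its subdomain $W\cap B'$ is the Milnor fiber of $f'$. Rescaling by the $\C^*$-action shows that this subdomain is deformation equivalent to the Milnor fiber of the principal part. By Proposition~\ref{prop: two}, we have $lg(W_f)=lg(W)\ge2$. So (1) implies (3).

The last assertion now follows for $\gamma(f)=0$ and for $\gamma(f)=2$. For $\gamma(f)=1$ we need to know that the link is not planar. This is a theorem of Ghiggini, Golla and Plamenevskaya \cite{ggp}: the only hypersurface singularities with planar links are those of type $A_n$, and these have $\gamma=0$.
\end{proof}

\begin{corollary}
For $2\le p\le q\le r$, the Milnor fiber of $x^p+y^q+z^r$ has Lefschetz genus at most one if and only if $p+q\le6$. Its Lefschetz genus is exactly two when $(p,q)$ is $(2,5)$ or $(2,6)$.
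\end{corollary}

We close with three questions which our method leaves open.

1) Is $lg(W_f)=\gamma(f)$ for every $f$? In particular, are there Stein surfaces of arbitrarily large Lefschetz genus?

2) Is there a Stein fillable contact $3$-manifold all of whose Stein fillings have Lefschetz genus at least two? By Proposition~\ref{prop: disk}, the bundles $(Y_{h,n},\xi_{BW})$ are not examples.

3) Is there a contractible Stein surface of Lefschetz genus at least two?

\begin{thebibliography}{99}

\bibitem{ao} S. Akbulut and B. Ozbagci, \emph{Lefschetz fibrations on compact Stein surfaces}, Geom. Topol. 5 (2001).

\bibitem{ao2} S. Akbulut and B. Ozbagci, \emph{On the topology of compact Stein surfaces}, Int. Math. Res. Not. (2002).

\bibitem{aw} M. Artin and G. Winters, \emph{Degenerate fibres and stable reduction of curves}, Topology 10 (1971).

\bibitem{bv} R. \.I. Baykur and J. Van Horn-Morris, \emph{Fillings of genus-1 open books and 4-braids}, Int. Math. Res. Not. (2018).

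\bibitem{cnp} C. Caubel, A. N\'emethi and P. Popescu-Pampu, \emph{Milnor open books and Milnor fillable contact 3-manifolds}, Topology 45 (2006).

\bibitem{el} Y. Eliashberg, \emph{A few remarks about symplectic filling}, Geom. Topol. 8 (2004).

\bibitem{et} J. B. Etnyre, \emph{Planar open book decompositions and contact structures}, Int. Math. Res. Not. (2004).

\bibitem{eo} J. B. Etnyre and B. Ozbagci, \emph{Invariants of contact structures from open books}, Trans. Amer. Math. Soc. 360 (2008).

\bibitem{bw} \emph{From the bundle of cooriented lines to unexpected genus-one open books on Seifert fibered contact manifolds}, arXiv:2612.11957.

\bibitem{ggp} P. Ghiggini, M. Golla and O. Plamenevskaya, \emph{Surface singularities and planar contact structures}, Ann. Inst. Fourier 70 (2020).

\bibitem{gi} E. Giroux, \emph{Structures de contact sur les vari\'et\'es fibr\'ees en cercles au-dessus d'une surface}, Comment. Math. Helv. 76 (2001).

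\bibitem{go} R. E. Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998).

\bibitem{gs} R. E. Gompf and A. I. Stipsicz, \emph{4-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.

\bibitem{ho} K. Honda, \emph{On the classification of tight contact structures II}, J. Differential Geom. 55 (2000).

\bibitem{li} T.-J. Li, \emph{Smoothly embedded spheres in symplectic 4-manifolds}, Proc. Amer. Math. Soc. 127 (1999).

\bibitem{lz} T.-J. Li and W. Zhang, \emph{Additivity and relative Kodaira dimensions}, in Geometry and analysis, No. 2, Adv. Lect. Math. 18, International Press, 2011.

\bibitem{lm1} P. Lisca and G. Mati\'c, \emph{Tight contact structures and Seiberg--Witten invariants}, Invent. Math. 129 (1997).

\bibitem{lm2} P. Lisca and G. Mati\'c, \emph{Stein 4-manifolds with boundary and contact structures}, Topology Appl. 88 (1998).

\bibitem{lvw1} S. Lisi, J. Van Horn-Morris and C. Wendl, \emph{On symplectic fillings of spinal open book decompositions I: Geometric constructions}, arXiv:1810.12017.

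\bibitem{lvw2} S. Lisi, J. Van Horn-Morris and C. Wendl, \emph{On symplectic fillings of spinal open book decompositions II: Holomorphic curves and classification}, arXiv:2010.16330.

\bibitem{lp} A. Loi and R. Piergallini, \emph{Compact Stein surfaces with boundary as branched covers of $B^4$}, Invent. Math. 143 (2001).

\bibitem{ms} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{os} M. Orbegozo Rodriguez and E. Stenhede, \emph{The support genus does not increase under contact connected sum}, arXiv:2607.19892.

\bibitem{oz} B. Ozbagci, \emph{Genus one Lefschetz fibrations on disk cotangent bundles of surfaces}, arXiv:1803.01649.

\bibitem{pl} O. Plamenevskaya, \emph{Contact structures with distinct Heegaard Floer invariants}, Math. Res. Lett. 11 (2004).

\bibitem{st} A. I. Stipsicz, \emph{On the geography of Stein fillings of certain 3-manifolds}, Michigan Math. J. 51 (2003).

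\bibitem{tan} A. Tanaka, \emph{A simple construction of Lefschetz fibrations on compact Stein surfaces}, arXiv:2512.06302.

\bibitem{t1} C. H. Taubes, \emph{$SW\Rightarrow Gr$: from the Seiberg--Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. 9 (1996).

\bibitem{t2} C. H. Taubes, \emph{The Seiberg--Witten invariants and 4-manifolds with essential tori}, Geom. Topol. 5 (2001).

\bibitem{u} M. Usher, \emph{Kodaira dimension and symplectic sums}, Comment. Math. Helv. 84 (2009).

\bibitem{wa} P. Wagreich, \emph{Elliptic singularities of surfaces}, Amer. J. Math. 92 (1970).

\bibitem{we} C. Wendl, \emph{Strongly fillable contact manifolds and $J$-holomorphic foliations}, Duke Math. J. 151 (2010).

\end{thebibliography}

\end{document}
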